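\documentclass[10pt]{article}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{condition}[theorem]{Condition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\bP}{\mathbf P}
\newcommand{\bE}{\mathbf E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cV}{\mathcal V}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\sd}{\mathsf d}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title{The Laplacian among Poissonian obstacles: Lifshitz-tail ratios, extreme eigenvalues, and Brownian pinning}
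\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the Laplacian in $\R^d$, $d\ge2$, with soft or hard obstacles at the points of a Poisson process. We prove that the lowest eigenvalues in a cube of side $\ell$ fluctuate on the scale $(\log\ell)^{-1-2/d}$, and converge on this scale to a Poisson process. In particular the principal eigenvalue has Gumbel fluctuations and the spectral gap is asymptotically exponential. This confirms a prediction of Sznitman, who proved a lower bound on the gap for hard balls. For soft obstacles we deduce that Brownian motion conditioned to survive until time $t$ ends near a single point, at a distance of order $t(\log t)^{-1-2/d}$, and we find the limit law of that point. The proofs rest on a ratio limit theorem for the Lifshitz tail. This comes from a finite form of the Morawetz identity, valid for bounded measurable potentials and for star-shaped hard obstacles with no boundary regularity.

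\paragraph{Keywords:} Poissonian obstacles, Kac--Luttinger model, spectral gap, Lifshitz tail, extreme values, Morawetz identity, pinning

\paragraph{AMS subject classifications:} 35P15, 60K37, 60G70, 82B44
\end{abstract}

\section{Introduction}

We study the lowest eigenvalues of the random operator
\begin{equation}\label{eq:H}
-\Delta+V,\qquad V(x):=\sum_{y\in\omega}W(x-y),\qquad\text{in }\ \R^d\setminus\bigcup_{y\in\omega}(y+K),
\end{equation}
with Dirichlet boundary conditions, where $d\ge2$ and
\begin{enumerate}
\item $\omega$ is a Poisson point process of constant intensity $\nu>0$,
\item the \emph{soft obstacle} $W\ge0$ is bounded, measurable and compactly supported, and
\item the \emph{hard obstacle} $K$ is compact and star-shaped, or empty.
\end{enumerate}
When $W=0$ and $K$ is a ball, this is the model of Kac and Luttinger \cite{KL} for a Bose gas among impurities. By the Feynman--Kac formula, \eqref{eq:H} also governs Brownian motion killed by the obstacles \cite{Sz98}.

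\paragraph{Aim and motivation.}
Let $\lambda_1\le\lambda_2\le\dots$ be the eigenvalues of \eqref{eq:H} in a cube of side $\ell$. The lowest ones come from rare \emph{clearings}: almost spherical regions, of radius of order $(\log\ell)^{1/d}$, that contain few obstacles. Our aim is to find the joint limit law of these eigenvalues. Their spacings govern the type of Bose--Einstein condensation in the gas \cite{Sz23}, and they decide how far a surviving Brownian particle travels to find a good clearing \cite{Sz97}.

\paragraph{Existing results on the eigenvalues.}
The work of Donsker and Varadhan \cite{DV} gives the leading term of the logarithm of the integrated density of states at low energy (the \emph{Lifshitz tail}). Sznitman proved that, almost surely for large $\ell$,
\begin{equation}\label{eq:window}
-(\log\ell)^{-(2+\chi)/d}\le\lambda_1-c_0(\log\ell)^{-2/d}\le C(\log\ell)^{-3/d},
\end{equation}
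with $c_0$ explicit and some $\chi>0$; see \cite[Chapter 4]{Sz98} and \cite[(0.4)]{Sz23}. He began the study of the fluctuations of $\lambda_1$ in \cite{Sz97}. In \cite{Sz23} he proved, for hard balls, that
\begin{equation}\label{eq:gapSz}
\lim_{\sigma\to0}\ \limsup_{\ell\to\infty}\ \PP\big(\lambda_2-\lambda_1<\sigma(\log\ell)^{-1-2/d}\big)=0 .
\end{equation}
He predicted there that this scale, which is much finer than the window \eqref{eq:window}, is the true size of the gap, so that $(\log\ell)^{1+2/d}(\lambda_2-\lambda_1)$ is tight. To our knowledge this prediction has remained open, and no limit law for $\lambda_1$ has been obtained in any dimension $d\ge2$.

\paragraph{Existing results on the surviving particle.}
For typical $\omega$, Brownian motion conditioned to survive until time $t$ is pinned in one of $t^{o(1)}$ islands of size $t^{o(1)}$, at distance $t^{1-o(1)}$ from its starting point \cite[Chapter 6]{Sz98}. For the random walk among hard Bernoulli obstacles, Ding and Xu \cite{DX19,DX20} reduced these islands to one ball; see also \cite{DFSX}. These works do not determine the order of the distance travelled when $d\ge2$.

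\paragraph{Informal account of the results, and of what is new.}
We prove the following.
\begin{itemize}
\item The integrated density of states obeys a ratio limit theorem on the scale on which it changes by a bounded factor (Theorem \ref{thm:ratio}).
\item The lowest eigenvalues and the positions of their eigenfunctions converge to a Poisson process (Theorem \ref{thm:poisson}). The rescaled gap converges to an exponential variable. This proves Sznitman's prediction, and extends \eqref{eq:gapSz} to soft and to non-spherical obstacles.
\item For soft obstacles, the endpoint of the surviving particle has an explicit limit law on the scale $t(\log t)^{-1-2/d}$, as does the logarithm of the survival probability (Theorem \ref{thm:BM}).
\end{itemize}

The starting point is the use of the Morawetz multiplier $x\cdot\nabla$ \cite{Mo} by Graham, Pembery and Spence \cite{GPS}. This multiplier generates dilations. It sees a zeroth-order coefficient $n$ only through $2n+x\cdot\nabla n$, and a Dirichlet obstacle only through a term whose sign is fixed by star-shapedness. A main point of \cite{GPS} is that bounds obtained in this way survive for $L^\infty$ coefficients and rough obstacles.

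A Poissonian medium traps waves strongly, so the hypotheses of \cite{GPS} fail. However, each obstacle is star-shaped about its own centre, and dilating the centres only changes the intensity of the process. For smooth disjoint obstacles inside a domain $D$, with normalised principal eigenfunction $\phi$, one finds formally that
\begin{equation}\label{eq:formal}
\frac{d}{ds}\Big|_{s=1}s^2\lambda_1(sD,s\omega)
=\sum_{y\in\omega}\Big[\int(2W+x\cdot\nabla W)\,\phi(y+x)^2-\int_{\partial K}(x\cdot\mathbf n)\,|\partial_{\mathbf n}\phi(y+x)|^2\Big].
\end{equation}
We prove a finite version of \eqref{eq:formal} that needs no smoothness. Conditionally on $\lambda_1$ being small, we then show two things. First, the obstacle terms are $o(\lambda_1)$, so a small dilation moves $\lambda_1$ as it would move the eigenvalue of an empty ball. Second, the Radon--Nikodym derivative of the dilation converges to an explicit constant. Both facts hold for contractions as well as expansions, and this is why we obtain a limit and not only a bound.

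\paragraph{Outline.}
The results are stated in \S\ref{sec:2}. Section \ref{sec:3} contains preliminary estimates, and \S\ref{sec:4} the Morawetz-type inequality and its probabilistic consequence. The spectral results are proved in \S\ref{sec:5}, and the result on Brownian motion in \S\ref{sec:6}.

\section{The model and the main results}\label{sec:2}

\subsection{The model and its scales}

\textbf{Notation.} $B_r(x)$ is the open ball of radius $r$, and $Q_L(x)$ the open axis-parallel cube of side $L$, centred at $x$; we omit $x$ when $x=0$. Functions are real-valued and are extended by zero to $\R^d$, and $\|\cdot\|$ is the $L^2$ norm. Positive constants $c,C$ depend only on $d,\nu,K,W$ unless we say otherwise.

\begin{condition}[The obstacles]\label{cond}
$d\ge2$. The set $K\subset B_1$ is compact, possibly empty, and $sK\subset K$ for $0\le s\le1$. The function $W\ge0$ is bounded and measurable, and vanishes outside $B_1$. Either $K$ has positive capacity or $W$ is not almost everywhere zero.
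\end{condition}

This condition is assumed throughout; the radius $1$ only fixes the unit of length. For a bounded open set $U$ let
\[
\cH(U):=H^1_0\Big(U\setminus\bigcup_{y\in\omega}(y+K)\Big),\qquad q(u):=\int\big(|\nabla u|^2+Vu^2\big).
\]
Let $\lambda_k(U)=\lambda_k(U,\omega)$ be the eigenvalues of $q$ on $\cH(U)$, in increasing order and with multiplicity; they equal $+\infty$ if $\cH(U)=\{0\}$. Put
\[
n(E,U):=\#\{k:\lambda_k(U)\le E\},\qquad p(E,L):=\PP\big(\lambda_1(Q_L)\le E\big).
\]
By the min-max principle, $n(E,Q_L)\le CE^{d/2}L^d$, and $n(E,U)\ge\sum_i n(E,U_i)$ for disjoint open sets $U_i\subset U$. Hence the \emph{integrated density of states}
\begin{equation}\label{eq:N}
N(E):=\lim_{L\to\infty}L^{-d}\,\EE\,n(E,Q_L)=\sup_{L>0}L^{-d}\,\EE\,n(E,Q_L)
\end{equation}
exists and is non-decreasing, and
\begin{equation}\label{eq:pN}
p(E,L)\le L^dN(E).
\end{equation}

\begin{definition}[The scales]
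Let $\Lambda$ be the principal Dirichlet eigenvalue of $-\Delta$ in $B_1$, and $\Phi_R\ge0$ the normalised principal eigenfunction in $B_R$. For $E>0$ let
\[
R(E):=(\Lambda/E)^{1/2},\qquad I(E):=\nu|B_{R(E)}|,\qquad b(E):=\frac1{|I'(E)|}=\frac{2E}{d\,I(E)} .
\]
For large $\ell$ let $E_\ell:=\inf\{E:N(E)\ge\ell^{-d}\}$ and $b_\ell:=b(E_\ell)$.
\end{definition}

The Lifshitz tail is the statement $\log N(E)\sim-I(E)$ as $E\to0$; it also follows from \eqref{eq:pN} and Propositions \ref{prop:tail} and \ref{prop:reduce} below. With $c_0:=\Lambda(\nu|B_1|/d)^{2/d}$, it gives
\begin{equation}\label{eq:scales}
E_\ell\sim c_0(\log\ell)^{-2/d},\qquad b_\ell\sim\frac{2c_0}{d^2}(\log\ell)^{-1-2/d}.
\end{equation}

\subsection{The results on the spectrum}\label{sec:spec}

\begin{theorem}[Ratio limit for the Lifshitz tail]\label{thm:ratio}
Locally uniformly in $x\in\R$,
\[
\lim_{E\to0}\frac{N\big(E+x\,b(E)\big)}{N(E)}=e^x .
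\]
\end{theorem}

\begin{theorem}[Poisson limit for the lowest eigenvalues]\label{thm:poisson}
Fix $k\ge1$, and let $\phi_1,\dots,\phi_k$ be orthonormal eigenfunctions for $\lambda_1(Q_\ell),\dots,\lambda_k(Q_\ell)$. There are random points $z_1,\dots,z_k$ such that, as $\ell\to\infty$,
\begin{equation}\label{eq:efn}
\min_\pm\big\|\phi_j\pm\Phi_{R(E_\ell)}(\cdot-z_j)\big\|\to0\quad\text{in probability},\qquad j\le k,
\end{equation}
and
\[
\Big(\frac{\lambda_j(Q_\ell)-E_\ell}{b_\ell},\ \frac{z_j}{\ell}\Big)_{j\le k}\to\big(\log\Gamma_j,\ U_j\big)_{j\le k}\quad\text{in law}.
\]
Here $\Gamma_1<\Gamma_2<\dots$ are the points of a unit-rate Poisson process on $(0,\infty)$. The $U_j$ are uniform in $Q_1$, and independent of each other and of the $\Gamma_j$.
\end{theorem}

The ratios $\Gamma_j/\Gamma_{j+1}$ are independent, with $\PP(\Gamma_j/\Gamma_{j+1}\le u)=u^j$. We therefore have the following.

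\begin{corollary}[Principal eigenvalue and spectral gap]
For $x\in\R$ and $\sigma\ge0$, as $\ell\to\infty$,
\begin{gather*}
\PP\big(\lambda_1(Q_\ell)>E_\ell+xb_\ell\big)\to\exp(-e^x),\\
\PP\big(\lambda_2(Q_\ell)-\lambda_1(Q_\ell)>\sigma(\log\ell)^{-1-2/d}\big)\to\exp\Big(-\frac{d^2\sigma}{2c_0}\Big).
\end{gather*}
More generally, the spacings $(\lambda_{j+1}(Q_\ell)-\lambda_j(Q_\ell))/b_\ell$ converge to independent exponential variables with means $1/j$.
\end{corollary}

\subsection{The result on Brownian motion}\label{sec:BMres}

In this subsection $K=\emptyset$. Under $\bP_x$, with expectation $\bE_x$, let $X$ be the Brownian motion with generator $\Delta$ started at $x$. Put
\[
A_t:=\int_0^tV(X_u)\,du,\qquad S_t:=\bE_0\big[e^{-A_t}\big],\qquad d\bP^\omega_t:=S_t^{-1}e^{-A_t}\,d\bP_0 .
\]
Thus $\bP_t^\omega$ is the law of the particle conditioned to survive until time $t$. Let $H_y$ be the entrance time of $\overline{B_1(y)}$, and define the cost of travel
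\[
\sd(x,y):=-\log\bE_x\big[e^{-A_{H_y}};\,H_y<\infty\big]\ge0 .
\]
We use the following published result.

\begin{theorem}[Sznitman's shape theorem {\cite{Sz94}, \cite[Chapter 5, Theorem 2.5]{Sz98}}]\label{thm:shape}
There is a deterministic norm $\alpha$ on $\R^d$ such that, almost surely, $\sd(0,x)/\alpha(x)\to1$ as $|x|\to\infty$.
\end{theorem}

\begin{theorem}[Limit law of the surviving particle]\label{thm:BM}
Let $K=\emptyset$, and put
\[
\ell_t:=\frac{2c_0}{d^2}\,\frac{t}{(\log t)^{1+2/d}},\qquad a:=\int_{\R^d}e^{-\alpha(z)}\,dz .
\]
There are points $Z_t=Z_t(\omega)$ such that, as $t\to\infty$,
\[
\bP_t^\omega\big(|X_t-Z_t|\le(\log t)^3\big)\to1\quad\text{in $\PP$-probability},
\]
and
\[
\Big(\frac{Z_t}{\ell_t},\ -\frac{\log S_t+tE_{\ell_t}}{\ell_t}\Big)\to(Z,Y)\quad\text{in law under }\PP .
\]
Here $Z$ and $Y$ are independent, $Z$ has density $a^{-1}e^{-\alpha(z)}$, and $\PP(Y>y)=\exp(-ae^y)$.
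\end{theorem}

\begin{remark}[Scope]
The centring $E_\ell$ is defined through $N$; we do not expand it to the precision $b_\ell$. Star-shapedness of $K$ is used only in Lemma \ref{lem:mor}, and no monotonicity is required of $W$. We do not prove Theorem \ref{thm:BM} for hard obstacles, where the cost of travel also involves the percolation of the vacant set.
\end{remark}

\subsection{Relation to earlier work}

\paragraph{Dilations of the Poisson process.}
The closest work is \cite{Sz23}. The idea of moving a low eigenvalue by expanding the Poisson process with ratio $1+O(1/\log\ell)$ is Sznitman's, and in \cite{Sz23} it gives comparisons of probabilities up to multiplicative constants. The ingredients added here are Lemma \ref{lem:mor}, the estimate \eqref{eq:virial}, and Lemma \ref{lem:deficit}. A commutator method was applied to repulsive Poissonian potentials by Tip \cite{Tip}, to prove absolute continuity of $N$ at high energy.

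\paragraph{Extreme eigenvalues in other models.}
Limit laws for the lowest eigenvalues are known for one-dimensional models \cite{GMS}, and for lattice potentials with doubly-exponential tails \cite{BK}. In \cite{BK} the analogue of Theorem \ref{thm:ratio} comes from adding a constant to the potential, an operation that is not available for \eqref{eq:H}.

\paragraph{Methods that we borrow.}
The Faber--Krahn analysis of clearings in \S\ref{sec:clear} follows ideas from \cite{Sz98,DX20,DFSX,Sz23}. The competition between cost of travel and eigenvalue in \S\ref{sec:6} is Sznitman's \cite[Chapter 6]{Sz98}. The passage from a Poisson limit to a limit law for the particle follows the plan of \cite{BKS}. Lemma \ref{lem:travel} uses the familiar multiscale device of stepping between sparse resonant regions; related estimates on the lattice are in \cite{DX19,DX20}. We give proofs of all these steps.

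\section{Preliminary estimates}\label{sec:3}

In \S\S\ref{sec:3} and \ref{sec:4}, $E$ is sufficiently small, $R=R(E)$, $I=I(E)\asymp R^d$ and $b=b(E)\asymp R^{-d-2}$. Limits are taken as $E\to0$. We call $L$ \emph{admissible} if $\frac12R(\log R)^3\le L\le2R(\log R)^3$. All estimates are uniform in admissible $L$.

\subsection{Background inequalities}

A function in $H^1(\R^d)$ belongs to $H^1_0(U)$ if and only if it vanishes quasi-everywhere (q.e.) outside $U$ \cite[Theorem 9.1.3]{AH}. Let $\lambda_k^0(U)$ be the Dirichlet eigenvalues of $-\Delta$ in a non-empty bounded open set $U$, without obstacles. The quantitative Faber--Krahn inequality \cite{BDV} and the Krahn--Szeg\H o inequality \cite[Theorem 4.1.1]{He} state that
\begin{equation}\label{eq:FK}
\lambda^0_1(U)\ge E\Big(\frac{|B_R|}{|U|}\Big)^{2/d}\Big(1+c\min_{B}\frac{|U\triangle B|^2}{|U|^2}\Big),\qquad
\lambda^0_2(U)\ge E\Big(\frac{2|B_R|}{|U|}\Big)^{2/d},
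\end{equation}
where $B$ ranges over the balls with $|B|=|U|$. We also use the IMS formula: if the $\chi_i$ are smooth and $\sum_i\chi_i^2=1$, then
\begin{equation}\label{eq:IMS}
\sum_iq(\chi_iu)=q(u)+\int\sum_i|\nabla\chi_i|^2u^2 .
\end{equation}

\begin{lemma}[Localisation and Agmon estimate]\label{lem:loc}
Let $U$ be bounded and open.

(i) For every $\rho>0$, $\lambda_1(U)\ge\inf_x\lambda_1(U\cap Q_\rho(x))-C\rho^{-2}$.

(ii) Let $\phi$ be a normalised eigenfunction in $U$ with eigenvalue $\lambda$. If $F$ is closed, $\gamma>0$ and $\lambda_1(U\setminus F)\ge\lambda+\gamma$, then $\int e^{\sqrt\gamma\,\dist(x,F)}\phi^2\le4$.
\end{lemma}

\begin{proof}
(i) Fix $\chi\in C_c^\infty(Q_1)$ with $\|\chi\|=1$, and let $\chi_x:=\rho^{-d/2}\chi((\cdot-x)/\rho)$. Then $\int\|\chi_xu\|^2dx=\|u\|^2$ and $\int q(\chi_xu)\,dx=q(u)+\rho^{-2}\|\nabla\chi\|^2\|u\|^2$.

(ii) Let $f:=e^{\sqrt\gamma\dist(\cdot,F)/2}-1$. Then $f\phi\in\cH(U\setminus F)$. Testing the eigenvalue equation with $f^2\phi$ gives
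\[
\gamma\|f\phi\|^2\le q(f\phi)-\lambda\|f\phi\|^2=\|\phi\nabla f\|^2\le\tfrac\gamma4\|(f+1)\phi\|^2 .
\]
Hence $\|f\phi\|\le1$ and $\|(f+1)\phi\|\le2$.
\end{proof}

\subsection{Low eigenvalues and clearings}\label{sec:clear}

Partition $\R^d$ into half-open cubes of side $r:=R^{1/(d+2)}$, called \emph{cells}. For a cube $D$, let $\cV(D)$ be the union of the cells that meet $D$ and contain no point of $\omega$. Let $G_\rho:=\bigcup_{y\in\omega}B_\rho(y)$.

\begin{lemma}[Poincar\'e inequalities]\label{lem:poin}
For $u\in\cH(D)$ and $\rho\in\{4,5\}$,
\[
\int_{G_\rho}u^2\le C\int_{G_{\rho+1}}\big(|\nabla u|^2+Vu^2\big),\qquad\int_{D\setminus\cV(D)}u^2\le CR\,q(u).
\]
\end{lemma}

\begin{proof}
For each fixed $\rho\ge2$ and each $y\in\omega$,
\begin{equation}\label{eq:poin}
\int_{B_\rho(y)}u^2\le C_\rho\int_{B_\rho(y)}\big(|\nabla u|^2+W(\cdot-y)u^2\big).
\end{equation}
Otherwise Rellich's theorem gives functions $u_j$ that vanish q.e.\ on $K$, converge in $H^1(B_\rho)$ to a non-zero constant, and satisfy $\int Wu_j^2\to0$. Then $K$ has zero capacity and $W=0$ a.e., contrary to Condition \ref{cond}.

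For the first claim, sum \eqref{eq:poin}, with radius $\rho+1$, over a maximal $1$-separated subset of $\omega$. For the second, take a cell containing a point $y\in\omega$. Let $Q$ be the concentric cube of side $3r$, and $\bar u$ the mean of $u$ over $Q$. Then $\int_Q|u-\bar u|^2\le Cr^2\int_Q|\nabla u|^2$. With \eqref{eq:poin} for $\rho=2$, this gives $\bar u^2\le Cr^2\int_Q(|\nabla u|^2+Vu^2)$. Thus $\int_Qu^2\le Cr^{d+2}\int_Q(|\nabla u|^2+Vu^2)$, and we sum over the occupied cells.
\end{proof}

\begin{lemma}[Truncation]\label{lem:trunc}
Suppose that $|\cV(D)|\le3|B_R|$ and $1\le\sigma\le2$. Let $0\le u\in\cH(D)$ be continuous in $D$ off the hard obstacles, with $\|u\|=1$ and $q(u)\le\sigma E$. Put
\[
\tau:=R^{-d/2-1/3},\qquad w:=(u-\tau)_+,\qquad U:=\{u>\tau\}.
\]
Then
\[
\|u-w\|\le CR^{-1/3},\qquad|U\setminus\cV(D)|\le CR^{d-1/3},\qquad|U|\ge\sigma^{-d/2}(1-CR^{-1/3})|B_R| .
\]
\end{lemma}

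\begin{proof}
By Lemma \ref{lem:poin}, $\int_{D\setminus\cV(D)}u^2\le C/R$. Since $u-w=\min(u,\tau)$, we get $\|u-w\|^2\le C/R+\tau^2|\cV(D)|$, which gives the first bound. The second is Chebyshev's inequality. Finally, $U$ is open, $w\in H^1_0(U)$ and $\|\nabla w\|^2\le\sigma E$, so \eqref{eq:FK} gives $|U|\ge\sigma^{-d/2}\|w\|^d|B_R|$.
\end{proof}

From now on $\kappa:=(5/4)^{2/d}$ and $\eta:=R^{-1/4}$.

\begin{proposition}[Tail bounds]\label{prop:tail}
Let $D$ be a cube with side between $2R$ and $R^2$. Let $\PP_{\nu'}$ be the Poisson law of intensity $\nu'\in[\nu/2,2\nu]$. Then
\begin{gather}
\PP(\lambda_1(D)\le E)\ge e^{-(1+C/R)I},\qquad\PP_{\nu'}(\lambda_1(D)\le E)\le e^{-(1-CR^{-1/3})\nu'|B_R|},\label{eq:t1}\\
\PP(\lambda_2(D)\le\kappa E)\le e^{-3I/2},\label{eq:t2}\\
\PP\big(|\cV(D)|>(1+\eta)|B_R|\big)\le e^{-\eta I/2}\,\PP(\lambda_1(D)\le E).\label{eq:t3}
\end{gather}
\end{proposition}

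\begin{proof}
If the ball of radius $R+1$ concentric with $D$ contains no point of $\omega$, then $\lambda_1(D)\le E$. This proves the lower bound in \eqref{eq:t1}.

At most $R^{2d}$ cells meet $D$, and $r^d\ge R^{1/2}$. For $m>0$ and $j:=\lceil m|B_R|/r^d\rceil$, a union bound over sets of $j$ cells therefore gives
\begin{equation}\label{eq:vac}
\PP_{\nu'}\big(|\cV(D)|\ge m|B_R|\big)\le\big(R^{2d}e^{-\nu'r^d}\big)^j\le e^{-(1-R^{-1/3})m\nu'|B_R|}.
\end{equation}
Taking $m=1+\eta$ proves \eqref{eq:t3}.

If $\lambda_1(D)\le E$, then Lemma \ref{lem:trunc}, applied to a non-negative principal eigenfunction $\phi_1$, gives $|\cV(D)|\ge(1-CR^{-1/3})|B_R|$. (This is trivial if $|\cV(D)|>3|B_R|$.) With \eqref{eq:vac}, this completes \eqref{eq:t1}.

Suppose that $\lambda_2(D)\le\kappa E$, and let $\phi_2\perp\phi_1$ be a second eigenfunction. If $\phi_2$ changes sign, take its positive and negative parts; if not, take $\phi_1$ and $|\phi_2|$. In either case we have two non-negative functions whose product is zero and whose Rayleigh quotients are at most $\kappa E$. Their sets $U$ in Lemma \ref{lem:trunc} are disjoint, so $|\cV(D)|\ge(\frac85-o(1))|B_R|$. Now \eqref{eq:vac} gives \eqref{eq:t2}.
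\end{proof}

\begin{lemma}[Little energy lies near the obstacles]\label{lem:shape}
Suppose that $\lambda_1(D)\le E$ and $|\cV(D)|\le(1+\eta)|B_R|$. Let $\phi\ge0$ be a normalised principal eigenfunction in $D$. Then $\|\phi-\Phi_R(\cdot-z)\|^2\le CR^{-1/8}$ for some $z$, and
\begin{equation}\label{eq:virial}
\int_{G_4}\big(|\nabla\phi|^2+\phi^2\big)\le CR^{-1/8}E .
\end{equation}
\end{lemma}

\begin{proof}
Apply Lemma \ref{lem:trunc} to $\phi$ with $\sigma=1$. Then $|U|=(1+O(\eta))|B_R|$ and $\|w\|=1+O(\eta)$. By \eqref{eq:FK}, $\|\nabla w\|^2\ge(1-C\eta)E$. Since $q(\phi)\le E$,
\begin{equation}\label{eq:outU}
\int_{U^c}|\nabla\phi|^2+\int V\phi^2\le C\eta E .
\end{equation}
Also $\lambda_1^0(U)\le(1+C\eta)E$. By \eqref{eq:FK} there is a point $z$ such that $U':=U\cup B_R(z)$ has $|U'|\le(1+C\eta^{1/2})|B_R|$. Applying \eqref{eq:FK} to $U'$ gives
\[
(1-C\eta^{1/2})E\le\lambda_1^0(U')\le E,\qquad\lambda_2^0(U')\ge\kappa E .
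\]

Let $e_1\ge0$ be the normalised principal eigenfunction of $-\Delta$ in $U'$. Consider any normalised $0\le f\in H^1_0(U')$ with $\|\nabla f\|^2\le(1+C\eta)E$. Its component $f^\perp$ orthogonal to $e_1$ satisfies
\[
(1-\kappa^{-1})\|\nabla f^\perp\|^2\le\|\nabla f\|^2-\lambda_1^0(U')\le C\eta^{1/2}E .
\]
As $\int fe_1\ge0$, it follows that $\|f-e_1\|^2+E^{-1}\|\nabla(f-e_1)\|^2\le C\eta^{1/2}$. This applies both to $w/\|w\|$ and to $\Phi:=\Phi_R(\cdot-z)$. Hence
\[
\|w-\Phi\|^2+E^{-1}\|\nabla(w-\Phi)\|^2\le C\eta^{1/2}=CR^{-1/8},
\]
which gives the first claim.

Next, $|\nabla\Phi|^2\le CER^{-d}$, and Lemma \ref{lem:poin} gives $|U\cap G_5|\le\tau^{-2}\int_{G_5}\phi^2\le CR^{d-4/3}$. Therefore
\[
\int_{U\cap G_5}|\nabla\phi|^2\le2\|\nabla(w-\Phi)\|^2+CER^{-4/3}\le CR^{-1/8}E .
\]
Adding \eqref{eq:outU} bounds $\int_{G_5}(|\nabla\phi|^2+V\phi^2)$ by $CR^{-1/8}E$. Lemma \ref{lem:poin} with $\rho=4$ then gives \eqref{eq:virial}.
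\end{proof}

\subsection{Reduction of the density of states to one cube}

The next result reverses \eqref{eq:pN}, at the price of an energy shift $o(b)$.

\begin{proposition}\label{prop:reduce}
For admissible $L$, we have $L^dN(E)\le(1+o(1))\,p(E+b/R,L)$.
\end{proposition}

\begin{proof}
\emph{Step 1: a cube of polynomial size.} Let $L_0:=R^{d+3}$, $L_1:=R^{d+2}$ and $D:=Q_{L_0}$. Take a partition $\sum_i\chi_i^2=1$ subordinate to the cubes $Q_{L_0}((L_0-L_1)i)$, $i\in\Z^d$, with $\sum_i|\nabla\chi_i|^2\le CL_1^{-2}$. Put $E':=E+CL_1^{-2}$. By \eqref{eq:IMS} and the min-max principle, $n(E,U)$ is at most the sum of $n(E',\cdot)$ over the cubes that meet $U$. Hence
\begin{equation}\label{eq:step1}
N(E)\le(L_0-L_1)^{-d}\,\EE\,n(E',D).
\end{equation}
Let $\mathcal G$ be the event that $\lambda_2(Q)>\kappa E$ for every cube $Q$ of side $L$ that meets $D$. Each such cube lies in a cube of side $L+1$ with integer centre. By \eqref{eq:t2} and the bound $n(E',D)\le|D|$,
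\begin{equation}\label{eq:bad}
\EE\big[n(E',D);\,\mathcal G^c\big]\le R^Ce^{-3I/2}.
\end{equation}

\emph{Step 2: on $\mathcal G$ the clearings are isolated.} Let $\rho:=C_1R$, with $C_1$ so large that the error term in Lemma \ref{lem:loc}(i) is at most $(\kappa-1)E/2$. Let $\mathcal F$ be the set of $x$ such that $Q_\rho(x)$ meets $D$ and $\lambda_1(Q_\rho(x))\le\kappa E$. Choose a maximal subset $\{x_i\}$ of $\mathcal F$ with $|x_i-x_j|_\infty\ge\rho$ for $i\ne j$.

The cubes $Q_\rho(x_i)$ are disjoint, so on $\mathcal G$ no two of them lie in one cube of side $L$. Thus $|x_i-x_j|_\infty>L-\rho$. Every $Q_\rho(x)$ with $x\in\mathcal F$ lies in $F:=\bigcup_i\overline{Q_{3\rho}(x_i)}$. Lemma \ref{lem:loc}(i) therefore gives $\lambda_1(D\setminus F)\ge(1+\kappa)E/2$.

\emph{Step 3: counting on $\mathcal G$.} Let $l:=R(\log R)^2$. Let $\mathcal S$ be the span of the eigenfunctions in $D$ with eigenvalue at most $E'$. Apply Lemma \ref{lem:loc}(ii), with $\gamma=(\kappa-1)E/4$, to an orthonormal basis of eigenfunctions of $\mathcal S$. Since $\dim\mathcal S\le|D|$, every normalised $u\in\mathcal S$ satisfies
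\[
\int_{D\setminus\bigcup_iQ_{l/2}(x_i)}u^2\le4|D|\,e^{-c(\log R)^2}=:\delta ,
\]
and $\delta$ decays faster than any power of $R$.

Choose $\chi_0^2+\sum_{i\ge1}\chi_i^2=1$, with gradients bounded by $C$, such that $\chi_i$ is supported in $Q_l(x_i)$ and equals $1$ on $Q_{l/2}(x_i)$. By \eqref{eq:IMS},
\[
\sum_{i\ge1}q(\chi_iu)\le E'+C\delta,\qquad\sum_{i\ge1}\|\chi_iu\|^2\ge1-\delta .
\]
With $E'':=E+b/R$, the min-max principle gives $n(E',D)\le\sum_in(E'',Q_l(x_i))$. On $\mathcal G$ each term is $0$ or $1$. If it is $1$, then $\lambda_1(Q_L(x))\le E''$ for all $x\in Q_{L-l}(x_i)$. The cubes $Q_{L-l}(x_i)$ are disjoint and lie in $Q_{L_0+2L}$, so
\[
(L-l)^d\,n(E',D)\le\int_{Q_{L_0+2L}}\mathbf 1\{\lambda_1(Q_L(x))\le E''\}\,dx\qquad\text{on }\mathcal G .
\]
Taking expectations and using \eqref{eq:step1} and \eqref{eq:bad}, we obtain
\[
L^dN(E)\le(1+o(1))\,p(E'',L)+R^Ce^{-3I/2}.
\]
The last term is $o(p(E'',L))$ by \eqref{eq:t1}.
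\end{proof}

\section{A Morawetz-type inequality and its consequences}\label{sec:4}

\subsection{The effect of a dilation on the principal eigenvalue}

\begin{lemma}[Finite form of \eqref{eq:formal}]\label{lem:mor}
There are $s_0\in(0,\frac12]$ and $C$ with the following property. Let $D=Q_L$ and $D^+=Q_{L+4}$. Let $\phi\ge0$ be a normalised eigenfunction for $\lambda:=\lambda_1(D,\omega)$, and put
\[
M:=\sup_x\#\big(\omega\cap D^+\cap B_4(x)\big).
\]
If $|s-1|\le s_0$, then
\begin{equation}\label{eq:mor}
s^2\lambda_1(sD,s\omega)\le\lambda+C\,|s-1|\,M\int_{G_4}\big(|\nabla\phi|^2+\phi^2\big),
\end{equation}
provided that the right-hand side is less than $\beta:=\Lambda/18$.
\end{lemma}

\begin{proof}
By a change of variables, $s^2\lambda_1(sD,s\omega)$ is the principal eigenvalue in $D$ for the original points $\omega$ and the obstacles
\[
W_s(x):=s^2W(sx),\qquad K_s:=s^{-1}K .
\]
Let $q_s$ be the corresponding form. Only the points of $\omega\cap D^+$ contribute to it.

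\emph{The soft part.} For $u\in H^1(B_2)$ we have $\int W_su^2=s^{2-d}\int W(x)u(x/s)^2dx$. Differentiating in $s$ puts the derivative on $u$, and so
\[
\Big|\int(W_s-W)u^2\Big|\le C|s-1|\,\|u\|^2_{H^1(B_2)}.
\]
Summing over the points gives
\begin{equation}\label{eq:soft}
q_s(\phi)\le\lambda+C|s-1|M\int_{G_4}\big(|\nabla\phi|^2+\phi^2\big).
\end{equation}
If $s\ge1$, then $K_s\subset K$ by star-shapedness. So $\phi$ is a valid trial function, and \eqref{eq:mor} follows. The same holds for all $s$ if $K=\emptyset$.

\emph{The hard part, for $s<1$.} Now $K\subset K_s\subset B_2$, and $\phi$ must be cut down. Let
\[
\cE(g):=\int_{B_3}\big(|\nabla g|^2-\beta g^2\big),\qquad\mathcal K:=\{g\in1+H^1_0(B_3):\ g=0\text{ q.e.\ on }K\}.
\]
Since $\beta<\lambda_1^0(B_3)$, the functional $\cE$ has a minimiser $g$ in $\mathcal K$, and we may take $g\ge0$. Fix $\zeta\in C_c^\infty(B_3)$ with $\zeta=1$ on $B_2$. For $s$ near $1$, the map $T_s(x):=x+(s-1)\zeta(x)x$ is a diffeomorphism of $B_3$ with $|DT_s-\mathrm{Id}|\le C(1-s)$. Hence $g_s:=g\circ T_s$ vanishes q.e.\ on $K_s$, and
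\[
\cE(g_s)\le\cE(g)+C(1-s).
\]

Let $m>0$, and let $u\in H^1(B_3)$ vanish q.e.\ on $K$ and satisfy $0\le u\le m$. Then $(u-mg_s)_+\in H^1_0(B_3)$. Because $K\subset K_s$, the function $m^{-1}\max(u,mg_s)$ belongs to $\mathcal K$. As in the classical proof that capacity is strongly subadditive, we deduce that
\begin{equation}\label{eq:submod}
\cE\big(\min(u,mg_s)\big)=\cE(u)+m^2\cE(g_s)-\cE\big(\max(u,mg_s)\big)\le\cE(u)+C(1-s)m^2 .
\end{equation}

Put $m_y:=\operatorname{ess\,sup}_{B_3(y)}\phi$. Start from $u=\phi$. For each $y\in\omega\cap D^+$ in turn, replace $u$ in $B_3(y)$ by $\min(u,m_yg_s(\cdot-y))$. At each step $u$ remains in $H^1(\R^d)$, remains non-negative, and decreases pointwise. So \eqref{eq:submod} applies at every step, and the potential term of $q_s$ does not increase. The final function $u$ vanishes q.e.\ outside $D$ and on every $y+K_s$, and
\[
q_s(u)-\beta\|u\|^2\le q_s(\phi)-\beta+C(1-s)\sum_ym_y^2 .
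\]
The zero extension of $\phi$ satisfies $-\Delta\phi\le\beta\phi$ weakly in $\R^d$. Hence $m_y^2\le C\int_{B_4(y)}\phi^2$ by \cite[Theorem 8.17]{GT}. Write $\lambda'$ for the right-hand side of \eqref{eq:mor}, with $C$ large enough. Using \eqref{eq:soft}, we obtain
\[
0\le q_s(u)\le\lambda'-\beta(1-\|u\|^2).
\]
Since $\lambda'<\beta$ and $\|u\|\le1$, this shows that $u\ne0$ and $q_s(u)\le\lambda'\|u\|^2$.
\end{proof}

\subsection{The effect of a dilation on probabilities}

In this subsection $L$ is admissible, $D$ and $D^+$ are as in Lemma \ref{lem:mor}, and
\[
\cA:=\{\lambda_1(D)\le E\},\qquad\mathcal N:=\#(\omega\cap D^+).
\]

\begin{lemma}[The number of missing points]\label{lem:deficit}
$\PP\big(\,\big|\mathcal N-\nu|D^+|+I\big|>R^{-1/7}I\ \big|\ \cA\big)\to0$.
\end{lemma}

\begin{proof}
Let $\Xi:=\mathcal N-\nu|D^+|+I$ and $|\theta|\le\frac12$. The event $\cA$ depends only on $\omega\cap D^+$, so
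\[
\EE\big[e^{\theta\Xi};\cA\big]=\exp\big(\nu|D^+|(e^\theta-1-\theta)+\theta I\big)\,\PP_{\nu e^\theta}(\cA).
\]
We use both bounds in \eqref{eq:t1}, the inequality $\theta-e^\theta\le-1$, and $|D^+|\le CI(\log R)^{3d}$. These give
\[
\EE\big[e^{\theta\Xi}\,\big|\,\cA\big]\le\exp\big(C\theta^2I(\log R)^{3d}+CR^{-1/3}I\big).
\]
Take $\theta=\pm R^{-1/6}$ and apply Markov's inequality. Since $\frac16+\frac17<\frac13$ and $I\ge cR^2$, the claim follows.
\end{proof}

\begin{proposition}[Comparison of tails]\label{prop:dil}
Fix $x\in\R$, and let $s:=\exp(-x/(dI))$. There is an energy $\widetilde E=E+(x+o(1))b$ such that
\[
p(\widetilde E,sL)\ge(e^x+o(1))\,p(E,L).
\]
\end{proposition}

\begin{proof}
The eigenvalue $\lambda_1(sD,\cdot)$ depends only on the points in $sD^+$. Changing variables in the series that defines the Poisson law in $sD^+$ gives, for any $\widetilde E$,
\begin{equation}\label{eq:RN}
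p(\widetilde E,sL)=\EE\Big[s^{d\mathcal N}e^{-(s^d-1)\nu|D^+|};\ \lambda_1(sD,s\omega)\le\widetilde E\Big].
\end{equation}
Let $\cA'$ be the part of $\cA$ on which
\[
|\cV(D)|\le(1+\eta)|B_R|,\qquad\big|\mathcal N-\nu|D^+|+I\big|\le R^{-1/7}I,\qquad M\le\log R .
\]
The event $\cA$ is decreasing in $\omega$, and $\{M>\log R\}$ is increasing. By the Harris inequality \cite[Theorem 20.4]{LP},
\[
\PP(M>\log R\mid\cA)\le\PP(M>\log R)\le R^C/\lfloor\log R\rfloor!\to0 .
\]
With \eqref{eq:t3} and Lemma \ref{lem:deficit}, this shows that $\PP(\cA')=(1+o(1))\,p(E,L)$.

On $\cA'$, Lemma \ref{lem:mor} and \eqref{eq:virial} give
\[
\lambda_1(sD,s\omega)\le s^{-2}E\big(1+C|s-1|R^{-1/8}\log R\big)=:\widetilde E .
\]
Since $b=2E/(dI)$, we have $\widetilde E=E+(x+o(1))b$. Also on $\cA'$, the logarithm of the weight in \eqref{eq:RN} equals
\[
-\frac xI\big(\mathcal N-\nu|D^+|\big)+O\big(|D^+|/I^2\big)=x+o(1),
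\]
uniformly in $\omega$. Restricting the expectation in \eqref{eq:RN} to $\cA'$ proves the claim.
\end{proof}

\section{Proofs of the results in \S\ref{sec:spec}}\label{sec:5}

\begin{proof}[Proof of Theorem \ref{thm:ratio}]
If $E_1=E+O(b(E))$, then $R(E_1)\sim R(E)$ and $b(E_1)\sim b(E)$. Let $L:=R(\log R)^3$ and $E_1:=E+b/R$, and fix real numbers $x'<x$. Apply Proposition \ref{prop:dil} at the energy $E_1$, with parameter $x'$. For small $E$ we have $\widetilde E\le E+xb$. By \eqref{eq:pN} and Proposition \ref{prop:reduce},
\[
N(E+xb)\ge\frac{p(\widetilde E,sL)}{(sL)^d}\ge(e^{x'}+o(1))\frac{p(E_1,L)}{L^d}\ge(e^{x'}+o(1))N(E).
\]
Thus $\liminf N(E+xb)/N(E)\ge e^x$ for every $x$, positive or negative.

Now apply this bound at $E_2:=E+xb$, with parameter $-x-\eps$, where $\eps>0$. For small $E$ we have $E_2-(x+\eps)b(E_2)\le E$. Hence $\liminf N(E)/N(E_2)\ge e^{-x-\eps}$. This proves convergence for each $x$. The convergence is locally uniform because $N$ is monotone and the limit is continuous.
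\end{proof}

We record two consequences. By definition, $N(E_\ell-\eps b_\ell)<\ell^{-d}\le N(E_\ell+\eps b_\ell)$ for every $\eps>0$. So Theorem \ref{thm:ratio} gives
\begin{equation}\label{eq:mean}
\ell^dN(E_\ell+xb_\ell)\to e^x .
\end{equation}
Next, combine \eqref{eq:pN}, Proposition \ref{prop:reduce} at the energy $E-\eps b(E)$, and Theorem \ref{thm:ratio}, and let $\eps\to0$. This gives
\begin{equation}\label{eq:equiv}
p(E,L)\sim L^dN(E)\qquad\text{as }E\to0,\ \text{ if }L\sim R(E)(\log R(E))^3 .
\end{equation}

The following construction is used again in \S\ref{sec:6}. Fix $m\ge1$, and let
\[
D:=Q_{m\ell},\qquad L:=R(E_\ell)(\log R(E_\ell))^3 .
\]
Place in $D$ a regular array of $n_\ell\sim(m\ell/L)^d$ open cubes of side $L$, at distance at least $4$ from each other and from $\partial D$. Their principal eigenvalues are independent and identically distributed. List them as $\mu_1\le\mu_2\le\dots$, breaking ties by a fixed rule. Let $D^j$ be the cube belonging to $\mu_j$, let $y_j$ be its centre, and let $\psi_j\ge0$ be a normalised principal eigenfunction in $D^j$.

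\begin{lemma}[Decoupling]\label{lem:dec}
For fixed $k$, the points $\big((\mu_j-E_\ell)/b_\ell,\ y_j/\ell\big)_{j\le k}$ converge in law to the $k$ points with smallest first coordinate of a Poisson process of intensity $e^xdx\,dz$ on $\R\times Q_m$. Moreover, for each $j$,
\begin{equation}\label{eq:close}
0\le\big(\mu_j-\lambda_j(D)\big)/b_\ell\to0\quad\text{in probability}.
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{eq:mean} and \eqref{eq:equiv}, $n_\ell\,p(E_\ell+xb_\ell,L)\to m^de^x$ for every $x$. The rescaled centres of the cubes equidistribute in $Q_m$. The first claim is therefore the Poisson limit theorem for independent rare events.

Let $n'(E):=\#\{j:\mu_j\le E\}$. The cubes are disjoint, so $n'(E)\le n(E,D)$ and $\lambda_j(D)\le\mu_j$. For $E=E_\ell+xb_\ell$, \eqref{eq:N} gives
\[
\PP\big(n(E,D)\ne n'(E)\big)\le\EE\big[n(E,D)-n'(E)\big]\le(m\ell)^dN(E)-n_\ell\,p(E,L)\to0 .
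\]
Suppose that $|\mu_j-E_\ell|\le x_0b_\ell$ and $\mu_j-\lambda_j(D)>\eps b_\ell$. Then $\lambda_j(D)\le E_\ell+xb_\ell<\mu_j$ for some $x\in\eps\Z$ with $|x|\le x_0+\eps$, and the two counts differ at that energy. There are finitely many such $x$, and $(\mu_j-E_\ell)/b_\ell$ is tight. This proves \eqref{eq:close}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:poisson}]
Take $m=1$ and write $\lambda_j=\lambda_j(Q_\ell)$. Lemma \ref{lem:dec} gives the convergence in law, with $y_j$ in place of $z_j$.

We show by induction on $j$ that $\min_\pm\|\phi_j\pm\psi_j\|\to0$ in probability. Complete the $\phi_i$ to an orthonormal basis of eigenfunctions, and write $\psi_j=\sum_ic_i\phi_i$. The $\psi_i$ are orthogonal, so the induction hypothesis gives $c_i\to0$ for $i<j$. From $\mu_j=\sum_ic_i^2\lambda_i$ we get
\[
(\lambda_{j+1}-\lambda_j)\sum_{i>j}c_i^2\le(\mu_j-\lambda_j)+(\lambda_j-\lambda_1)\sum_{i<j}c_i^2 .
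\]
After division by $b_\ell$, the right-hand side tends to $0$ in probability, while $(\lambda_{j+1}-\lambda_j)/b_\ell$ has a strictly positive limit in law. Thus $c_j^2\to1$.

Finally, fix $x$ and let $E:=E_\ell+xb_\ell$. By \eqref{eq:t3}, the probability that some cube of the array has $|\cV|>(1+\eta)|B_R|$ is $o(n_\ell\,p(E,L))=o(1)$. Off this event, if $\mu_k\le E$, Lemma \ref{lem:shape} shows that each $\psi_j$ with $j\le k$ is within $o(1)$ of a translate of $\Phi_{R(E)}$. Let $z_j\in\Z^d$ minimise $\|\psi_j-\Phi_{R(E_\ell)}(\cdot-z_j)\|$. Since $R(E)\sim R(E_\ell)\to\infty$ and $x$ is arbitrary, this minimum tends to $0$ in probability. This proves \eqref{eq:efn}. It also forces $|z_j-y_j|\le CL=o(\ell)$ with probability tending to one, so $z_j$ may replace $y_j$.
\end{proof}

\section{Proof of the result in \S\ref{sec:BMres}}\label{sec:6}

In this section $K=\emptyset$, $t$ is large, $h:=\log t$ and $E^+:=2c_0h^{-2/d}$. ``With high probability'' means with $\PP$-probability tending to $1$ as $t\to\infty$. We write $T_U:=\inf\{u\ge0:X_u\notin U\}$ for open $U$, and $H_\Gamma$ for the entrance time of a closed set $\Gamma$.

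Let $U\subset Q_{3t}$ be open. At time $1$, the Feynman--Kac semigroup in $U$ maps $L^2$ to $L^\infty$ with norm at most $C$. Hence, for all $x$ and $u\ge0$,
\begin{equation}\label{eq:T1}
\bE_x\big[e^{-A_u};u<T_U\big]\le Ct^{d/2}e^{-\lambda u}\qquad\text{if }0\le\lambda\le\min(\lambda_1(U),2).
\end{equation}
Writing $e^{\lambda T}=1+\lambda\int_0^Te^{\lambda u}du$, we deduce that
\begin{equation}\label{eq:T2}
\bE_x\big[e^{\lambda T_U-A_{T_U}}\big]\le t^{2d}\qquad\text{if }0\le\lambda\le\min(\lambda_1(U)-1/t,\,1).
\end{equation}

\subsection{The cost of reaching a distant set}

\begin{lemma}[Rough bounds on the cost]\label{lem:rough}
With high probability, $V\le h$ in $Q_{4t}$, $\lambda_1(Q_{3t})\ge E^+/4$, and, for all $x,y,z\in Q_{2t}$,
\begin{gather}
h^{-1}|x-y|-Ch\le\sd(x,y)\le Ch(1+|x-y|),\label{eq:d1}\\
\sd(x,z)\le\sd(x,y)+\sd(y,z)+Ch.\label{eq:d2}
\end{gather}
\end{lemma}

\begin{proof}
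The bound on $V$ follows from the Poisson tail. The bound on $\lambda_1$ follows from \eqref{eq:pN} and the Lifshitz tail, because $I(E^+/4)=2^{d/2}dh$.

For the upper bound in \eqref{eq:d1}, force the path to stay within distance $\frac12$ of a point moving from $x$ to $y$ at unit speed. This argument is valid for all $x,y\in Q_{3t}$. For the lower bound, we may assume $\rho:=|x-y|\ge2$. Let $u:=\rho/\sqrt{E^+}$. A path either moves a distance $c\rho$ by time $u$, or stays in $Q_{3t}$ and away from $\overline{B_1(y)}$ until time $u$. By the Gaussian tail and \eqref{eq:T1},
\[
e^{-\sd(x,y)}\le Ct^{d/2}e^{-c\rho\sqrt{E^+}},
\]
and $\sqrt{E^+}\ge ch^{-1/2}$.

Let $f:=e^{-\sd(\cdot,z)}$. The strong Markov property gives $f(x)\ge e^{-\sd(x,y)}\inf_{\overline{B_1(y)}}f$. So \eqref{eq:d2} follows if this infimum is at least $e^{-Ch}f(y)$. For $|y-z|\le3$, use the upper bound in \eqref{eq:d1}. For $|y-z|>3$, $f$ is a positive solution of $\Delta f=Vf$ in $B_2(y)$, and we use Harnack's inequality \cite[Theorem 8.20]{GT} along a chain of balls of radius $h^{-1/2}$.
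\end{proof}

\begin{lemma}[Travel and survival costs add]\label{lem:travel}
Fix $\eps\in(0,\frac16]$. There is $C_\eps$ such that the following holds with high probability. For every open $D'\subset Q_t$, every closed $\Gamma$, every $\lambda\le\min(\lambda_1(D'),E^+)$ and every $u\le t$,
\[
\bE_0\big[e^{-A_u};\ H_\Gamma\le u<T_{D'}\big]\le\exp\Big(-u\lambda-(1-3\eps)\inf_\Gamma\alpha+h^{C_\eps}\Big).
\]
\end{lemma}

\begin{proof}
\emph{Step 1: the environment.} We work on the event of Lemma \ref{lem:rough}. By Theorem \ref{thm:shape} we may also assume that $\sd(0,z)\ge(1-\eps)\alpha(z)-h$ for all $z$.

Let $F$ be the union of the cubes $\overline{Q_h(x)}$, $x\in\Z^d\cap Q_{2t}$, for which $\lambda_1(Q_h(x))\le2E^+/\eps$. Lemma \ref{lem:loc}(i), with $\rho=h-1$, gives
\begin{equation}\label{eq:offF}
\lambda_1(Q_t\setminus F)\ge E^+/\eps+1/t .
\end{equation}
By \eqref{eq:pN} and the Lifshitz tail, a given cube is selected with probability at most $t^{-c_\eps}$, for some $c_\eps>0$. Fix an integer $n>2(d+1)/c_\eps$, and let $r_i:=h^{10i}$ for $1\le i\le n$. Consider the annuli
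\[
\{y:\ h^{-4}r_i\le|y-x|\le h^4r_i\},\qquad1\le i\le n .
\]
For fixed $x\in\Z^d$, the $n$ events that $F$ comes within distance $\sqrt d$ of these annuli are independent, and each has probability at most $t^{-c_\eps/2}$. By a union bound we may assume that, for every $x\in Q_t$, at least one of the annuli misses $F$.

\emph{Step 2: reduction to an exit problem.} We may assume that $\Gamma\subset\overline{Q_t}$ is non-empty. Let $\lambda':=(\lambda-1/t)_+$ and $U:=D'\setminus\Gamma$. Then $\lambda_1(U)\ge\lambda'+1/t$. If $0\notin U$, the claim follows from \eqref{eq:T1}, so assume that $0\in U$. Define
\[
\Psi(x):=\bE_x\big[e^{\lambda'T_U-A_{T_U}};\ X_{T_U}\in\Gamma\big].
\]
Then $\Psi\le t^{2d}$ by \eqref{eq:T2}, and $\Psi=\mathbf 1_\Gamma$ outside $U$. By the strong Markov property at $T_U$ and \eqref{eq:T1}, the expectation in the lemma is at most $Ct^{d/2}e^{-u\lambda}\Psi(0)$. To bound $\Psi(0)$, put
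\[
\sigma:=1-2\eps,\qquad\Sigma:=(F\cap U)\cup\Gamma,\qquad\Psi^*:=\sup_{z\in\Sigma}e^{-\sigma\sd(0,z)}\Psi(z)<\infty .
\]

\emph{Step 3: moving outside $F$.} Start at $y\in U$ and stop at $T:=T_{U\setminus F}$. Then $\Psi(y)=\bE_y[e^{\lambda'T-A_T}\Psi(X_T)]$, and $\Psi(X_T)=0$ unless $X_T\in\Sigma$. H\"older's inequality, \eqref{eq:offF} and \eqref{eq:T2} give
\[
\bE_y\big[e^{\lambda'T-A_T};X_T\in\overline{B_1(z)}\big]\le\bE_y\big[e^{\lambda'T/\eps-A_T}\big]^\eps e^{-(1-\eps)\sd(y,z)}\le t^{2d}e^{-(1-\eps)\sd(y,z)} .
\]
Cover $\Sigma$ by at most $Ct^d$ unit balls centred in $\Sigma$. On each ball, $\sd(0,\cdot)$ varies by at most $Ch$. Hence
\begin{equation}\label{eq:star}
\Psi(y)\le e^{Ch}\,\Psi^*\sup_{z\in\Sigma}\exp\big(\sigma\sd(0,z)-(1-\eps)\sd(y,z)\big).
\end{equation}
In particular $\Psi(0)\le e^{Ch}\Psi^*$.

\emph{Step 4: leaving $F$.} Let $x\in F\cap U$ with $\dist(x,\Gamma)>h^4r_n$. Choose $\rho\in\{r_1,\dots,r_n\}$ whose annulus about $x$ misses $F$. Stopping on leaving $U\cap B_\rho(x)$ and using \eqref{eq:T2}, we get
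\[
\Psi(x)\le t^{2d}\sup\{\Psi(y):\ y\in U,\ |y-x|=\rho\}.
\]
For such $y$ and every $z\in\Sigma$, we claim that
\begin{equation}\label{eq:claim}
\sigma\sd(0,z)-(1-\eps)\sd(y,z)\le\sigma\sd(0,x)-h^2 .
\end{equation}
By the choice of $\rho$ there are two cases, and we use \eqref{eq:d1} and \eqref{eq:d2} in each.
\begin{itemize}
\item If $|z-x|<h^{-4}\rho$, then $\sd(0,z)\le\sd(0,x)+Ch^{-3}\rho$ and $\sd(y,z)\ge\rho/(2h)$.
\item If $|z-x|>h^4\rho$, then $\sd(0,z)\le\sd(0,x)+Ch\rho+\sd(y,z)$ and $\sd(y,z)\ge h^3\rho/2$.
\end{itemize}
Since $\rho\ge h^{10}$ and $1-\eps-\sigma=\eps$, \eqref{eq:claim} holds in both cases for large $t$.

With \eqref{eq:star}, this gives $e^{-\sigma\sd(0,x)}\Psi(x)\le\frac12\Psi^*$. So the supremum defining $\Psi^*$ may be restricted to points within distance $h^4r_n$ of $\Gamma$. By \eqref{eq:d1} and \eqref{eq:d2},
\[
\Psi^*\le t^{2d}\exp\Big(-\sigma\inf_{z\in\Gamma}\sd(0,z)+Ch^5r_n\Big).
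\]
The lower bound on $\sd(0,\cdot)$ from Step 1 completes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{thm:BM}}

Write $\ell=\ell_t$. By \eqref{eq:scales}, $tb_\ell/\ell\to1$ and $E_\ell\sim E^+/2$. Fix a large $m$, and use the objects $D=Q_{m\ell}$, $L$, $D^j$, $\mu_j$, $y_j$, $\psi_j$ of Lemma \ref{lem:dec}. Here $o(1)$ denotes a quantity that tends to $0$ in probability. Put
\[
\xi_j:=\frac{t(\mu_j-E_\ell)+\alpha(y_j)}{\ell},
\]
and let $J$ be the first index that minimises $\xi_j$.

The map $(x,z)\mapsto(x+\alpha(z),z)$ sends the intensity $e^xdx\,dz$ to $e^\xi d\xi\,e^{-\alpha(z)}dz$. So Lemma \ref{lem:dec} shows that $J$ is tight, and that $\min_{j\ne J}\xi_j-\xi_J$ has a strictly positive limit in law. It also shows that $(y_J/\ell,\xi_J)$ converges in law to a pair $(Z^m,Y^m)$, defined like $(Z,Y)$ but with $e^{-\alpha}\mathbf 1_{Q_m}$ in place of $e^{-\alpha}$.

\emph{Step 1: lower bound on $S_t$.} Consider the cube of side $L+2$ concentric with $D^J$. Its Feynman--Kac kernel at time $1$, between any two points of $\overline{D^J}$, is at least
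\begin{equation}\label{eq:kernel}
e^{-h-CL^2}\ge e^{-h^2}.
\end{equation}
Also $\|\psi_J\|_\infty\le C$, so $\int\psi_J\ge c$. Confining the path to $D^J$ after time $1$, we get $\bE_x[e^{-A_t}]\ge c\,e^{-h^2-t\mu_J}$ for $x\in D^J$. Since $A_t\le A_{H_{y_J}+t}$, the strong Markov property and Theorem \ref{thm:shape} give
\begin{equation}\label{eq:lower}
\log S_t\ge-\sd(0,y_J)-t\mu_J-2h^2=-tE_\ell-\ell(\xi_J+o(1)).
\end{equation}

\emph{Step 2: paths that leave $D$.} The function $b$ is increasing. So Theorem \ref{thm:ratio} gives $N(E-b_\ell)\le e^{-1/2}N(E)$ for all $E\le E_\ell$, once $\ell$ is large. Hence $\ell^dN(E_\ell-xb_\ell)\le Ce^{-x/2}$ for all $x\ge0$. Put $m_i:=2^im$. By \eqref{eq:pN}, outside an event of probability at most $C\sum_{i\ge1}m_i^de^{-\sqrt{m_i}/2}$,
\[
\lambda_1(Q_{m_i\ell})\ge E_\ell-\sqrt{m_i}\,b_\ell\qquad\text{for all }i\ge1 .
\]
Suppose that this holds and that $m_i\ell\le t$. By Lemma \ref{lem:travel} with $\eps=\frac16$, the paths that leave $Q_{m_{i-1}\ell}$ but not $Q_{m_i\ell}$ by time $t$ contribute to $S_t$ at most
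\[
\exp\big(-tE_\ell+\ell(2\sqrt{m_i}-cm_i)+h^C\big).
\]
The paths that leave $Q_{t/2}$ contribute at most $Ce^{-ct}$. So, for large $m$, all paths that leave $D$ contribute at most $\exp(-tE_\ell-c_1m\ell)$, with $c_1>0$ independent of $m$. By \eqref{eq:lower} this is $o(S_t)$ if $\xi_J\le c_1m-1$.

The events excluded in this step have limiting probability at most $\delta_m$, where $\delta_m\to0$ as $m\to\infty$. We work outside them.

\emph{Step 3: paths that stay in $D$.} Fix $k$, and work on the event $t(\mu_{k+1}-E_\ell)/\ell>\xi_J+1$. On this event $J\le k$, and its limiting probability tends to $1$ as $k\to\infty$. Let
\[
D_j:=D\setminus\bigcup_{i<j}\overline{D^i},\qquad\mu_0:=0 .
\]
The sets $D^1,\dots,D^{j-1},D_j$ are disjoint. Hence $\lambda_{j-1+i}(D)\le\max(\mu_{j-1},\lambda_i(D_j))$ for $i\ge1$. By Lemma \ref{lem:dec}, with high probability $\mu_{j-1}<\lambda_j(D)$ for all $j\le k+1$. For these $j$ we then have
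\begin{equation}\label{eq:Dj}
\lambda_1(D_j)\ge\lambda_j(D)=\mu_j-o(b_\ell),\qquad\lambda_2(D_j)\ge\lambda_{j+1}(D).
\end{equation}

Let $u\in\{t-\sqrt t,\,t\}$. Let $j(u)$ be the least $j\le k$ such that the path enters $\overline{D^j}$ by time $u$, with $j(u):=k+1$ if there is none. For $j\le k$, apply Lemma \ref{lem:travel} with $D'=D_j$, $\Gamma=\overline{D^j}$, $\lambda=\lambda_j(D)$ and $\eps$ arbitrarily small. Since $\sqrt t=o(\ell)$, this gives
\[
\bE_0\big[e^{-A_u};\ u<T_D,\ j(u)=j\big]\le\exp\big(-tE_\ell-\ell(\xi_j+o(1))\big).
\]
For $j=k+1$, \eqref{eq:T1} gives the same bound with $\xi_J+1$ in place of $\xi_j$. Combining these bounds with Steps 1 and 2, and using $A_t\ge A_u$, we obtain
\begin{gather}
\log S_t=-tE_\ell-\ell(\xi_J+o(1)),\label{eq:St}\\
\bP_t^\omega\big(H\le t-\sqrt t,\ t<T_{D_J}\big)=1-o(1),\qquad\text{where }H:=H_{\overline{D^J}}.\label{eq:hit}
\end{gather}

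\emph{Step 4: the endpoint.} Let $k_u(x,y)$ be the Feynman--Kac kernel of $D_J$. Condition on the event in \eqref{eq:hit} and on the path up to time $H$. Then $X_t$ has density proportional to $k_u(x,\cdot)$, where $x=X_H\in\overline{D^J}$ and $u=t-H\ge\sqrt t$.

Put $\gamma:=h^{-3}=o(b_\ell)$. By \eqref{eq:Dj} and Lemma \ref{lem:dec}, with high probability
\[
\lambda_1(D_J)\le\mu_J,\qquad\min\big(\lambda_2(D_J),\lambda_1(D_{J+1})\big)\ge\mu_J+\gamma .
\]
Let $\varphi\ge0$ be the normalised principal eigenfunction in $D_J$. Expanding $\psi_J$ in the eigenfunctions of $D_J$ gives
\[
\Big(\int\psi_J\varphi\Big)^2\ge1-\frac{\mu_J}{\lambda_2(D_J)}\ge\gamma ,
\]
and so $\int_{D^J}\varphi\ge ch^{-3/2}$. By \eqref{eq:kernel}, $c_x:=\int k_1(x,\cdot)\varphi\ge e^{-2h^2}$. Since $\|k_1(x,\cdot)\|\le C$, the spectral theorem gives
\[
\big\|e^{(u-1)\lambda_1(D_J)}k_u(x,\cdot)-c_x\varphi\big\|_{L^1}\le Ct^{d/2}e^{-(\sqrt t-1)\gamma}=o\Big(c_x\int\varphi\Big),
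\]
uniformly in $x$ and $u$. Lemma \ref{lem:loc}(ii), with $U=D_J$ and $F=\overline{D^J}$, gives
\[
\int_{|y-y_J|>h^3}\varphi\le2t^{d/2}e^{-h^{3/2}/4}=o\Big(\int\varphi\Big).
\]
Together with \eqref{eq:hit}, these bounds show that
\begin{equation}\label{eq:end}
\bP_t^\omega\big(|X_t-y_J|>h^3\big)=o(1).
\end{equation}

\emph{Step 5: conclusion.} Letting $k\to\infty$, we have proved \eqref{eq:St} and \eqref{eq:end} for each large $m$, outside an event of limiting probability at most $\delta_m$. Moreover $(Z^m,Y^m)\to(Z,Y)$ in law as $m\to\infty$. By a diagonal argument we can let $m=m_t$ tend to infinity so slowly that \eqref{eq:St} and \eqref{eq:end} hold in probability and $(y_J/\ell,\xi_J)\to(Z,Y)$ in law. The theorem follows with $Z_t:=y_J$. \qed

{\footnotesize
\begin{thebibliography}{99}

\bibitem{AH} D.~R. Adams and L.~I. Hedberg, \emph{Function Spaces and Potential Theory}, Springer, 1996.

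\bibitem{BK} M.~Biskup and W.~K\"onig, Eigenvalue order statistics for random Schr\"odinger operators with doubly-exponential tails, \emph{Comm. Math. Phys.} 341 (2016), 179--218.

\bibitem{BKS} M.~Biskup, W.~K\"onig and R.~S. dos Santos, Mass concentration and aging in the parabolic Anderson model with doubly-exponential tails, \emph{Probab. Theory Related Fields} 171 (2018), 251--331.

\bibitem{BDV} L.~Brasco, G.~De Philippis and B.~Velichkov, Faber--Krahn inequalities in sharp quantitative form, \emph{Duke Math. J.} 164 (2015), 1777--1831.

\bibitem{DFSX} J.~Ding, R.~Fukushima, R.~Sun and C.~Xu, Distribution of the random walk conditioned on survival among quenched Bernoulli obstacles, \emph{Ann. Probab.} 49 (2021), 206--243.

\bibitem{DX19} J.~Ding and C.~Xu, Poly-logarithmic localization for random walks among random obstacles, \emph{Ann. Probab.} 47 (2019), 2011--2048.

\bibitem{DX20} J.~Ding and C.~Xu, Localization for random walks among random obstacles in a single Euclidean ball, \emph{Comm. Math. Phys.} 375 (2020), 949--1001.

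\bibitem{DV} M.~D. Donsker and S.~R.~S. Varadhan, Asymptotics for the Wiener sausage, \emph{Comm. Pure Appl. Math.} 28 (1975), 525--565.

\bibitem{GT} D.~Gilbarg and N.~S. Trudinger, \emph{Elliptic Partial Differential Equations of Second Order}, 2nd ed., Springer, 1983.

\bibitem{GPS} I.~G. Graham, O.~R. Pembery and E.~A. Spence, The Helmholtz equation in heterogeneous media: a priori bounds, well-posedness, and resonances, \emph{J. Differential Equations} 266 (2019), 2869--2923.

\bibitem{GMS} L.~N. Grenkova, S.~A. Molchanov and Yu.~N. Sudarev, On the basic states of one-dimensional disordered structures, \emph{Comm. Math. Phys.} 90 (1983), 101--123.

\bibitem{He} A.~Henrot, \emph{Extremum Problems for Eigenvalues of Elliptic Operators}, Birkh\"auser, 2006.

\bibitem{KL} M.~Kac and J.~M. Luttinger, Bose--Einstein condensation in the presence of impurities, \emph{J. Math. Phys.} 14 (1973), 1626--1628; II, 15 (1974), 183--186.

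\bibitem{LP} G.~Last and M.~Penrose, \emph{Lectures on the Poisson Process}, Cambridge University Press, 2018.

\bibitem{Mo} C.~S. Morawetz, Decay for solutions of the exterior problem for the wave equation, \emph{Comm. Pure Appl. Math.} 28 (1975), 229--264.

\bibitem{Sz94} A.-S. Sznitman, Shape theorem, Lyapounov exponents, and large deviations for Brownian motion in a Poissonian potential, \emph{Comm. Pure Appl. Math.} 47 (1994), 1655--1688.

\bibitem{Sz97} A.-S. Sznitman, Fluctuations of principal eigenvalues and random scales, \emph{Comm. Math. Phys.} 189 (1997), 337--363.

\bibitem{Sz98} A.-S. Sznitman, \emph{Brownian Motion, Obstacles and Random Media}, Springer, 1998.

\bibitem{Sz23} A.-S. Sznitman, On the spectral gap in the Kac--Luttinger model and Bose--Einstein condensation, \emph{Stochastic Process. Appl.} 166 (2023); arXiv:2203.08123.

\bibitem{Tip} A.~Tip, Absolute continuity of the integrated density of states of the quantum Lorentz gas for a class of repulsive potentials, \emph{J. Phys. A} 27 (1994), 1057--1069.

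\end{thebibliography}}

\end{document}
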